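\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Quad}{\mathrm{Quad}}
\newcommand{\Gen}{\mathrm{Gen}}
\newcommand{\Time}{\mathrm{Time}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}

\title{Strong convergence of distances\\ in random dyadic quadtrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A square is subdivided by repeatedly cutting a uniformly chosen piece into four equal squares. We show that the least number of pieces needed to join two points, divided by a power of the number of steps, converges \emph{almost surely} and uniformly to a random geodesic metric on the square, and that the shortest paths between given points converge as well. This proves a conjecture of Benjamini. The proof works in every dimension.
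\end{abstract}

\section{Introduction}

Several basic costs in a quadtree are counts of the cells met by a curve. For a vertical line one gets the partial match query. In the quadtree of Finkel \& Bentley \cite{FB} built on $n$ uniform points, its mean is of order $n^{(\sqrt{17}-3)/2}$ \cite{FGPR,CJ}. Broutin, Neininger and Sulzbach \cite{BNS} found the limit process, and Curien \cite{Cur} showed that for each line the rescaled count converges almost surely. These results rest on additivity: the count is a sum over subrectangles, which gives a martingale and an equation for the exponent. Here we \emph{minimize} the count over all curves joining two points. It becomes a distance, additivity is lost, and the question is whether the quadtree itself converges as a metric space. We answer it for the quadtree whose cells are cut at their centers.

The model is the following. Fix $d\geq 2$. Give each closed dyadic cube $Q\subset[0,1]^d$ an independent exponential variable $\omega_Q$ of mean one, called its clock. The unit cube is born at time $0$. A cube $Q$ lives for a time $\omega_Q$ and is then replaced by its $2^d$ children. Let $\Quad(t)$ be the set of cubes alive at time $t$, which we call cells. At each jump of this process a uniformly chosen cell is split, whatever its size. A \emph{chain} is a sequence of cells in which consecutive terms intersect. For $x,y\in[0,1]^d$ we set
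\[
D_t(x,y):=\min\big\{n:\ \text{there is a chain }Q_1,\dots,Q_n\in\Quad(t)\text{ with }x\in Q_1,\ y\in Q_n\big\}.
\]
We write $\widehat D_t(x,y)$ for the same minimum when consecutive cells are required to have a $(d-1)$-dimensional intersection.

For $d=2$, Benjamini \cite{Ben13} (see also \cite{Ben10}) proposed this subdivision as a simple model of a random planar geometry. He conjectured that the distance between opposite corners after $n$ splittings, divided by some deterministic function of $n$, has a non-degenerate random limit, and he asked whether the geodesics stabilize. Our main result is:

\begin{theorem}\label{main}
Let $d\geq2$. There exist constants $\theta\in(0,1)$ and $\widehat c\in[1,d]$, and a random metric $D_\infty$ on $[0,1]^d$, such that
\[
e^{-\theta t}D_t\ \xrightarrow[t\to\infty]{a.s.}\ D_\infty
\qquad\text{and}\qquad
e^{-\theta t}\widehat D_t\ \xrightarrow[t\to\infty]{a.s.}\ \widehat c\cdot D_\infty
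\]
uniformly on $[0,1]^d\times[0,1]^d$. Almost surely, $D_\infty$ is geodesic and induces the usual topology.
\end{theorem}

In particular the rescaled adjacency graph of the cells converges almost surely, in the Gromov--Hausdorff sense, to a space homeomorphic to the cube. The next two corollaries answer Benjamini's questions. Put $b:=2^d-1$ and let $\sigma_n$ be the time of the $n$-th splitting. Since $\#\Quad(t)$ is a Markov branching process without deaths, $e^{-bt}\#\Quad(t)$ converges almost surely to a positive variable $W$, see \cite[Chapter III]{AN}.

\begin{corollary}\label{discrete}
Almost surely $n^{-\theta/b}D_{\sigma_n}$ converges uniformly to $(b/W)^{\theta/b}D_\infty$. The limiting distance between two opposite corners is positive, finite and not almost surely constant. The same holds for $\widehat D$, with the factor $\widehat c$.
\end{corollary}

\begin{corollary}\label{geodesics}
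For fixed $x\neq y$ there is almost surely a unique $D_\infty$-geodesic from $x$ to $y$. As $t\to\infty$, the shortest chains from $x$ to $y$, for $D_t$ or $\widehat D_t$, converge to it in the Hausdorff distance.
\end{corollary}

For comparison, when $d=2$ the number of cells met by a vertical line with non-dyadic abscissa is a Yule process, of order $e^t$. The inequality $\theta<1$ says that optimal curves are cheaper than partial match queries by a power of the number of cells.

The birth times of the cubes form a branching random walk, so $D_\infty$ is a metric attached to a multiplicative cascade. Such metrics were studied on the interval by Benjamini \& Schramm \cite{BS}. Khristoforov, Kleptsyn and Triestino \cite{KKT} state the problem for the square and solve its analogue on hierarchical graphs, where the pieces are glued at finitely many points. For the planar Gaussian free field, the Liouville metric was built by Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} and Gwynne \& Miller \cite{GM}, and almost sure convergence is due to Devlin \cite{Dev}. Ding, Gwynne and Zhuang \cite{DGZ} proved tightness for log-correlated Gaussian fields in higher dimension, and the preprint \cite{OAI} treats graph distances in critical Fortuin--Kasteleyn maps. None of these results applies here. Our field is not Gaussian, and adjacent cells can have arbitrarily different sizes.

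We borrow several ideas. A variance bound for the logarithm of a distance is the basis of \cite{DDDF}, and a zero-one law is used in \cite{DGZ} to exclude degenerate limits. Improving the Lipschitz constants between two metrics by forcing geodesics through a pattern is the strategy of \cite{GM}, and an iterative improvement appears in \cite{Dev}. The resampling that does the forcing goes back to van den Berg \& Kesten \cite{BK}. The two main new ingredients are a Peierls estimate valid for every dyadic tiling, and a cheap pattern that squeezes geodesics through two prescribed points. Together they give a summable rate, from which we get both the pure exponential normalization and the almost sure convergence.

Section \ref{sec:norm} finds the order of magnitude of the distances. The Peierls estimate is in Section \ref{sec:geo} and the pattern in Section \ref{sec:bottle}. Section \ref{sec:proofs} proves the three statements above, and Section \ref{sec:comments} discusses the Finkel--Bentley quadtree, which our proof does not cover.

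\section{The normalization}\label{sec:norm}

We first fix the vocabulary. Distances and diameters in $\mathbb R^d$ refer to the sup norm. The positive constants $c,C$ may change from line to line and depend only on $d$ unless we say otherwise. A dyadic cube $Q$ of side $2^{-k}$ has generation $\Gen(Q)=k$. Its birth time $\Time(Q)$ is the sum of the clocks of its strict ancestors, and $3Q$ is the concentric cube three times as large. Two sets \emph{overlap} if their interiors meet. We often use the following fact:
\begin{equation}\label{grid}
\text{two dyadic cubes of side at least $2^{-k}$, at distance less than $2^{-k}$, intersect.}
\end{equation}

A \emph{tiling} $\cT$ is a finite family of non-overlapping dyadic cubes (the tiles) covering $[0,1]^d$. Its depth is the largest generation of a tile, and $D_\cT$ is its chain distance. We write $P_\cT$ for the law of the process started from $\cT$. It is realized by treating the clocks of the strict ancestors of the tiles as zero. Let $(\cF_t)$ be the filtration of $\Quad$. Given $\cF_s$, the future has law $P_{\Quad(s)}$.

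Both distances increase when the tiling is refined. They are thus non-decreasing in $t$ and non-increasing in each clock. A \emph{geodesic} for $D_t$ or $\widehat D_t$ is a chain achieving the minimum, chosen by a fixed rule when needed. Two cells containing a point $z$ can be joined face to face through at most $d-1$ other cells, by moving through the orthants at $z$. Hence $D_t\leq\widehat D_t\leq dD_t$, and $\widehat D_t$ satisfies the triangle inequality up to an additive $d$. For the same reason, for either distance:
\begin{equation}\label{reroute}
\begin{array}{c}
\text{if two cells of a geodesic both meet a chain of $n$ cells, then}\\
\text{the stretch of the geodesic between them has at most $Cn$ cells.}
\end{array}
\end{equation}

\subsection{Upper bounds}

If $\Time(Q)\leq t$, let $\Delta_t(Q)$ be the largest chain distance between two points of $Q$ when only cells of $\Quad(t)$ inside $Q$ are allowed. Otherwise set $\Delta_t(Q)=0$. Write $\Delta_t=\Delta_t([0,1]^d)=\|D_t\|_\infty$. Under $P_\cT$, let $\Delta^{(k)}_t$ be the maximum of $\Delta_t(Q)$ over the cubes lying $k$ generations below a tile of $\cT$. Put $\kappa:=\frac{\log2}{2(d+1)}$, fix an integer $p_0$ with $1+\kappa p_0\geq2\cdot4^d$, and define
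\[
w(t):=\max_{0\leq s\leq t}\ e^{\kappa(t-s)}\,\|\Delta_s\|_{L^{p_0}} .
\]
Call $t$ a \emph{record time} if $w(t)=\|\Delta_t\|_{L^{p_0}}$. For each $t$, a maximizer $t^*\leq t$ is a record time and $w(t)=e^{\kappa(t-t^*)}w(t^*)$. From $\Delta_{t+1}\leq\sum_{Q\in\Quad(1)}\Delta_{t+1}(Q)$ we get $\|\Delta_{t+1}\|_{L^{p_0}}\leq C\|\Delta_t\|_{L^{p_0}}$. Therefore $w(0)=1$ and
\begin{equation}\label{growth}
e^{\kappa s}w(t)\ \leq\ w(t+s)\ \leq\ Ce^{Cs}w(t),\qquad s,t\geq0 .
\end{equation}

\begin{lemma}\label{upper}
For $t\geq0$ and $p\geq p_0$ we have $\|\Delta_t\|_{L^p}\leq Cp\,w(t)$ and, under $P_\cT$,
\[
\|\Delta_t^{(k)}\|_{L^p}\leq Cp\,(\#\cT)^{1/p}\,2^{-k/p}\,w(t).
\]
\end{lemma}

\begin{proof}
Fix $T$ and set $\mu_p=\sup_{t\leq T}E[(\Delta_t/w(t))^p]$. This is finite, and at most $1$ for $p\leq p_0$. All children of the unit cube contain its center. So after the first splitting, $\Delta_t$ is at most $\Delta_t(Q)+\Delta_t(Q')$ for some pair of distinct children. Condition on the first clock and use \eqref{growth}. For an integer $p>p_0$ this gives
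\[
\mu_p\leq1+\binom{2^d}{2}\frac1{1+\kappa p}\sum_{i=0}^p\binom pi\mu_i\mu_{p-i},
\qquad\text{hence}\qquad
\frac{\mu_p}{p!}\leq\frac12+\frac12\sum_{i=1}^{p-1}\frac{\mu_i}{i!}\,\frac{\mu_{p-i}}{(p-i)!}.
\]
Comparison with the Catalan numbers yields $\mu_p\leq4^pp!$ for every $T$, which is the first bound. By \eqref{growth}, the sum of $E_\cT[\Delta_t(Q)^p]$ over the cubes $k$ generations below a given tile is then at most $2^{dk}(1+\kappa p)^{-k}(Cp\,w(t))^p$. The second bound follows.
\end{proof}

Thus $\Delta_t/w(t)$ has uniformly exponential tails. By \eqref{grid} we also have equicontinuity:
\begin{equation}\label{equi}
E\Big[\sup_{|x-y|<2^{-k}}D_t(x,y)\Big]\leq C2^{-k/p_0}w(t)+2 .
\end{equation}

\subsection{A Poincar\'e inequality}

We work under $P_\cT$. Let $X$ be the minimum of $D_t$, or of $\widehat D_t$, over a fixed non-empty set of pairs of points, and let $\gamma$ be a geodesic achieving it. For a cube $Q$ contained in a tile, let $X^Q$ be the value of $X$ after decreasing $\omega_Q$ by $1$ if $\omega_Q\geq1$, and set $X^Q=X$ otherwise. Let $\xi_Q$ be the number of cells of $\Quad(t+1)$ that lie in the cells of $\gamma$ contained in $Q$. The next lemma is in the spirit of Kesten's variance bound \cite{Kes}.

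\begin{lemma}\label{poincare}
If $\varphi$ is monotone and $\varphi(X)\in L^2$, then
$\Var\,\varphi(X)\leq C\sum_QE_\cT[(\varphi(X^Q)-\varphi(X))^2]$.
Moreover $0\leq X^Q-X\leq\min(\xi_Q,C\Delta_{t+1}(Q))$ and, summing over the cubes $k$ generations below a tile,
\[
\sum_QE_\cT[\xi_Q^2\mid\cF_t]\leq C\,X\min\big(X,\Delta^{(k)}_t\big).
\]
\end{lemma}

\begin{proof}
Write an exponential variable as $\omega=N+U$, where the integer part $N$ and the fractional part $U$ are independent. Let $f$ be monotone, $N'=\max(N,1)$ and $g_i=|f(U+i)-f(U+i-1)|$. Then $|f(\omega)-f(1)|\leq g_1+\dots+g_{N'}$, whose square is at most $2\sum_{i\leq N'}2^{N'-i}g_i^2$. Since $2<e$ we have $E[2^{N'-i};N'\geq i]\leq CP(N=i)$. Hence $\Var f(\omega)\leq CE[(f(\omega)-f(\omega-1))^2;\omega\geq1]$. The first claim follows by tensorization of the variance.

Decreasing $\omega_Q$ by $1$ has no effect on $\Quad(t)$ if $\Time(Q)>t$. Otherwise it replaces the part of $\Quad(t)$ inside $Q$ by that of $\Quad(t+1)$. We can repair $\gamma$ by using the descendants of its cells, or by redrawing it between its first and last visits to $Q$. This gives the second claim. Finally let $\ell_Q$ be the number of cells of $\gamma$ in $Q$. The branching property gives $E_\cT[\xi_Q^2\mid\cF_t]\leq C\ell_Q^2$. For fixed $k$ the $\ell_Q$ sum to at most $X$, and $\ell_Q\leq C\Delta_t(Q)$ by \eqref{reroute}.
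\end{proof}

The usual passage from a Poincar\'e inequality to concentration \cite{GrM} gives the following.

\begin{lemma}\label{conc}
If $\lambda$ is large enough, $\#\cT\leq e^\lambda$ and $0<\varepsilon<1$, then for all $t\geq0$
\[
P_\cT\big(|X-E_\cT X|>\varepsilon E_\cT X+\lambda^6\varepsilon^{-1}w(t)\big)\leq e^{-\lambda}.
\]
\end{lemma}

\begin{proof}
Put $\Sigma_t=\sum_k\Delta_t^{(k)}$ and $B=\lambda^3w(t)$. Lemma \ref{upper} gives $\|\Sigma_{t+1}\|_{L^\lambda}\leq C\lambda^2w(t)$, so $P_\cT(\Sigma_{t+1}>B)\leq e^{-40\lambda}$. It also gives $\|X\|_{L^2}\leq C\lambda e^\lambda w(t)$. Let $\mu$ be a median of $X$ and $h=A(\sqrt{\mu B}+\lambda B)$, where $A$ is a large constant. For $0\leq a\leq\mu+3\lambda h$ apply Lemma \ref{poincare} to $\varphi(v)=\min(1,(v-a)_+/h)$.

On $\{\Sigma_{t+1}\leq B\}$ we have $\Sigma_t\leq B$, and $\varphi(X^Q)=\varphi(X)$ unless $|X-a|<h$. This event therefore contributes at most $C(a+h)Bh^{-2}P_\cT(|X-a|<h)$ to the bound on the variance. Its complement contributes at most $Ch^{-2}E_\cT[\xi\,\Sigma_{t+1};\Sigma_{t+1}>B]\leq e^{-8\lambda}$. Here $\xi$ is the number of cells of $\Quad(t+1)$ inside $\gamma$, and $\|\xi\|_{L^2}\leq C\|X\|_{L^2}$. For $A$ large we obtain
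\[
P_\cT(X\leq a)\,P_\cT(X\geq a+h)\ \leq\ \Var\,\varphi(X)\ \leq\ \tfrac1{200}P_\cT(|X-a|<h)+e^{-8\lambda}.
\]
So each step of $2h$ away from the median divides either tail by $100$, up to an error $2e^{-8\lambda}$. Hence $P_\cT(|X-\mu|>3\lambda h)\leq e^{-4\lambda}$, and $|E_\cT X-\mu|\leq4\lambda h$ by Cauchy--Schwarz. As $\mu\leq2E_\cT X$, we have $7\lambda h\leq\varepsilon E_\cT X+C\lambda^2B/\varepsilon$.
\end{proof}

\subsection{Lower bounds}

For $0<r\leq1$ let $I_t(r):=\min\{D_t(x,y):|x-y|\geq r\}$. We also need a local version. Let $U$ be a union of cubes of a given generation $k$. Start these cubes at time $0$ and run their subdivisions until time $s$. Let $Y_s(U,r)$ be the least number of cells in a chain of diameter at least $r$ in the resulting tiling of $U$. It depends only on the clocks of the subcubes of these cubes. If they are all born by time $T$, then at any time $t\geq T+s$ a chain inside $U$ of diameter at least $r$ has at least $Y_s(U,r)$ cells. If $\diam U\leq2^{i-k}$, we can map the cubes of $U$ onto cubes of generation $i$ by a similarity, and monotonicity in the clocks shows that
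\begin{equation}\label{local}
Y_s(U,r)\ \text{ stochastically dominates }\ I_s(2^{k-i}r).
\end{equation}

\begin{proposition}\label{lower}
For each $r\in(0,1]$ we have $\ \sup_{t\geq0}E\big[\log^2(I_t(r)/w(t))\big]<\infty$.
\end{proposition}

\begin{proof}
\textsc{A zero-one law.} Let $X$ be the minimum of $D_t$ over a set of pairs and $Z=\log(w(t)/X)$. Since $E[e^{-Z}]\leq1$, we have $EZ\geq0$ and $EZ_-\leq1$. By Lemma \ref{upper}, $V=\sum_k2^{k/(2p_0)}\Delta^{(k)}_t/w(t)$ has bounded mean. Lemma \ref{poincare} with $\varphi=\log$ gives
\begin{equation}\label{varlog}
\Var Z\leq C\,E\Big[\sum_k\min\big(1,2^{-k/(2p_0)}Ve^Z\big)\Big]\leq C\,E[1+V+Z_+]\leq C(1+EZ).
\end{equation}
So if $EZ\to\infty$ along a sequence, then $Z\to\infty$ in probability. If instead the medians of $Z$ are bounded above, then $EZ^2$ is bounded.

\textsc{Record times.} Suppose that $E\log(w(t_n)/I_{t_n}(r))\to\infty$ along a sequence of record times; necessarily $t_n\to\infty$. Write $x\sim y$ if $D_{t_n}(x,y)/w(t_n)\to0$ in probability. By \eqref{equi} this is a closed equivalence relation. If a set of pairs is cut into finitely many pieces, its variable $Z$ is the maximum of those of the pieces, so $EZ\to\infty$ for one of the pieces along a subsequence. Repeat this with smaller and smaller pieces and extract diagonally. By \eqref{varlog} and \eqref{equi}, we may thus assume that $x\sim y$ for some $x\neq y$.

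Let $\psi$ be a similarity from $[0,1]^d$ onto an axis-parallel subcube of side $2^{-i}$ whose corners have dyadic rational coordinates. We claim that $\psi(x)\sim\psi(y)$. Choose $k$ such that $\psi$ maps the cubes of generation $k$ to dyadic cubes. Let $D^k_t$ be the distance obtained when all cubes of generation $k$ start at time $0$. Then $D_t^k\leq D_{t+T}$ if these cubes are born by time $T$, and $E[D_{t+T}(x,y)\mid\cF_t]\leq e^{bT}D_t(x,y)$. Hence $D^k_{t_n}(x,y)/w(t_n)\to0$ in probability. The claim follows because $D_t(\psi(x),\psi(y))\leq D^{k+i}_t(\psi(x),\psi(y))$, which is stochastically smaller than $D^k_t(x,y)$.

By closedness, $z\sim z+2^{-i}v$ whenever $z$ is at distance more than $2^{-i}$ from the boundary and $v$ is the image of $y-x$ by a signed permutation of the coordinates. These vectors span $\mathbb R^d$, so all points are equivalent. Then \eqref{equi} shows that $\Delta_{t_n}/w(t_n)\to0$ in probability, and in $L^{p_0}$ by Lemma \ref{upper}. This is impossible at record times. The proposition therefore holds along record times.

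\textsc{All times.} Write $t=t^*+s$ with $t^*$ a record time and $w(t)=e^{\kappa s}w(t^*)$. By \eqref{varlog} it suffices to bound the median of $I_t(r)/w(t)$ from below. For bounded $s$ this follows from $I_t\geq I_{t^*}$, so let $s$ be large. Put $k=\lfloor s/(2d+2)\rfloor$, so that $2^k\geq e^{\kappa s}/2$. All cubes of generation $k$ are born by time $s$, except with probability at most $2^{(d+1)k}e^{-s/2}\to0$.

Call such a cube $Q$ bad if $Y_{t^*}(3Q\cap[0,1]^d,2^{-k})<\varepsilon w(t^*)$. By \eqref{local}, this has probability at most $\delta$, where $\delta\to0$ with $\varepsilon$. Let $n=\lceil r2^k\rceil$. There are at most $2^{dk}3^{dn}$ chains of $n$ distinct cubes of generation $k$. Each contains $3^{-d}n$ cubes with non-overlapping blocks $3Q$, and half of those are bad with probability at most $2^n\delta^{3^{-d}n/2}$. Fix $\varepsilon$ so small that the union bound tends to $0$ as $s\to\infty$. With probability tending to one, every chain of $\Quad(t)$ of diameter at least $r$ then goes from $Q$ to the outside of $3Q$ for $cn$ good cubes with non-overlapping blocks. So it has at least $cn\varepsilon w(t^*)\geq cr\varepsilon w(t)$ cells.
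\end{proof}

\section{A geometric estimate}\label{sec:geo}

We now start from an arbitrary tiling and show that, at time $\tau$, a long chain must pay a price of order $w(\tau)$ in many places. The difficulty is that a tile can have any number of neighbors, and that a chain can cut the corner of a large tile almost for free.

Let $K\geq1$ and $J>2K$ be integers to be fixed. The \emph{shells} of a tile $R$ of generation $k$ are the sets
\[
S=\big\{z\in[0,1]^d:\ (\nu-1)2^{-k-J}\leq\operatorname{dist}(z,R)\leq\nu2^{-k-J}\big\},\qquad \nu=2,3,\dots,2^{J-2K}.
\]
They are unions of cubes of generation $k+J$. The \emph{support} of $S$ is the set of dyadic cubes of generation at least $k-K$ that overlap $S$.

\begin{lemma}\label{geometry}
One can choose $K$ and $J$, depending only on $d$, so that the following holds. Let $\cT$ be a tiling of depth $H$ and suppose $D_\cT(x,y)\geq H+40$. Let $\cV\subset\cT$ and let $\pi=(R_1,\dots,R_n)$ be a shortest chain from $x$ to $y$ made of tiles of $\cV$.
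\begin{enumerate}[(i)]
\item As $\cV$ varies, there are at most $C^n$ possibilities for $\pi$ with $n$ tiles.
\item There exist $\mathcal I\subset\{2,\dots,n-3\}$ with $\#\mathcal I\geq cn$, and shells $S_i$ of $R_i$ for $i\in\mathcal I$, with pairwise disjoint supports and the following properties. The generations of $R_i,R_{i+1},R_{i+2}$ differ by at most $2K$, and each tile of $\cV$ overlapping $S_i$ has generation at least $\Gen(R_i)-K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By minimality, non-consecutive tiles of $\pi$ are disjoint, and a tile of $\cV$ meets at most three tiles of $\pi$. Let $\cA$ be the set of dyadic cubes containing a tile of $\pi$.

\textsc{The tree $\cA$ is small.} Let $a_k$ and $n_k$ be the numbers of cubes of generation $k$ in $\cA$ and in $\pi$. Fix $j$ with $2^j\geq2\cdot3^d$. Take $Q\in\cA$ of generation $k$, containing $R_i$, such that neither $x$ nor $y$ is interior to $3Q$. Follow $\pi$ from $R_i$ in each direction, up to the first tile not contained in the interior of $3Q$. By \eqref{grid}, a tile of generation less than $k$ met on the way touches $Q$, and two such tiles intersect. So they cannot occur in both directions. Hence some subchain of $\pi$ inside $3Q$, with all generations at least $k$, joins $Q$ to the boundary of $3Q$. Either it contains a tile of generation less than $k+j$, or $3Q$ contains at least $2^j$ cubes of $\cA$ of generation $k+j$. Therefore
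\[
a_k\leq2\cdot3^d+3^d(n_k+\dots+n_{k+j-1})+\tfrac12a_{k+j}.
\]
Summing over $k\leq H\leq n$ gives $\#\cA\leq C_1n$. There are at most $C^n$ rooted subtrees of this size in the $2^d$-ary tree. The tiles of $\pi$ are the leaves of $\cA$, and they determine $\pi$ up to reversal. This proves (i).

\textsc{Most tiles have no large neighbor.} Put $k_i=\Gen(R_i)$. Let $V_i$ be a largest tile of $\cV$ meeting $R_i$, and $h_i=k_i-\Gen(V_i)\geq0$. There are $h_i$ cubes of $\cA$ that contain $R_i$ and are smaller than $V_i$, and they all meet $V_i$. A cube meets at most $3^d$ larger tiles, and a tile equals $V_i$ for at most three indices. So $\sum h_i\leq3^{d+1}C_1n$, and we can fix $K$ such that $h_i>K$ for at most $n/20$ indices. At least $3n/4$ indices $i\in\{2,\dots,n-3\}$ then satisfy $h_i,h_{i+1},h_{i+2}\leq K$. For these, the last two properties in (ii) hold with any shell, since a tile larger than $R_i$ that overlaps a shell of $R_i$ meets $R_i$ by \eqref{grid}.

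\textsc{Choice of the shells.} Say that $Q\in\cA$ spoils a shell of $R_i$ if $\Gen(Q)=k_i+J$ and $3Q$ overlaps that shell. In this case $Q\subset3R_i$, so each $Q$ spoils at most $3^{d+1}$ shells in total. For $J$ large, at most $n/4$ tiles thus have all their shells spoiled. This leaves $n/2$ indices as above, each with an unspoiled shell $S_i$.

Take two of them with $k_{i'}>k_i+J+K$. The cubes in the support of $S_{i'}$ lie within $2^{K+1-k_{i'}}\leq2^{-k_i-J}$ of $R_{i'}$. So they lie in $3Q$, where $Q\in\cA$ is the ancestor of $R_{i'}$ of generation $k_i+J$, and they do not overlap $S_i$. Consequently two supports can meet only if $|k_i-k_{i'}|\leq J+K$ and $\operatorname{dist}(R_i,R_{i'})\leq C2^{-k_i}$. Each support meets a bounded number of others, and a greedy selection gives $\mathcal I$.
\end{proof}

A \emph{triple} is a chain of three distinct tiles whose generations differ by at most $2K$. Each tile belongs to at most $C$ triples. Given $\varepsilon$ and $\tau$, a triple is \emph{costly} for a chain $\gamma$ of cells from $x$ to $y$ if its tiles contain neither $x$ nor $y$, and contain two cells of $\gamma$ whose positions along $\gamma$ differ by at least $\varepsilon w(\tau)$.

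\begin{proposition}\label{peierls}
There exist $\varepsilon,\delta,c>0$ such that the following holds for all large $\tau$. Let $\cT$ have depth $H$ and $N:=D_\cT(x,y)\geq H+40$. Suppose that each tile is declared \emph{faulty} with probability at most $\delta$, independently of the other tiles (but not necessarily of the clocks). Then with $P_\cT$-probability at least $1/2$, every chain from $x$ to $y$ in $\Quad(s)$, $s\geq\tau$, has at least $cN$ costly triples without a faulty tile.
\end{proposition}

\begin{proof}
Call a shell $S$ of a tile of generation $k$ \emph{tight} if the following two conditions hold. First, for each cube of generation $k+J$ in $S$, the variables $\omega_Q$ of its strict ancestors of generation at least $k-K$ sum to at most $T$. Second, $Y_{\tau-T}(S,2^{-k-J})\geq\varepsilon w(\tau)$. Both conditions refer to the i.i.d.\ variables $\omega_Q$, before any is set to zero, and involve only the support of $S$. By \eqref{growth}, \eqref{local} and Proposition \ref{lower}, we can choose $T$ and then $\varepsilon$ so that every shell is tight with probability at least $1-\delta$.

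There are at most $C^n$ choices of $(\pi,\mathcal I,(S_i))$ as in Lemma \ref{geometry}. For a given choice, the probability that a quarter of the $S_i$ are not tight, or that $\#\mathcal I/12$ tiles of $\pi$ are faulty, is at most $2^{n+1}\delta^{cn}$. Fix $\delta$ so that the sum over all $n$ and all choices is at most $1/2$, and assume that none of these events occurs.

Given $\gamma$, apply Lemma \ref{geometry} to the set $\cV$ of tiles containing a cell of $\gamma$. Then $n\geq N$. For half of the $i\in\mathcal I$, the shell $S_i$ is tight and $(R_i,R_{i+1},R_{i+2})$ has no faulty tile. We show that these triples are costly. They avoid $x$ and $y$ by minimality of $\pi$. Suppose that a cell of $\gamma$ overlaps a cube $Q\subset S_i$ of generation $k_i+J$. The tile of this cell has generation at least $k_i-K$, so the ancestors of $Q$ of smaller generation are split at time $0$, and $Q$ is born by time $T$. The cell thus lies in $Q$, and even in a cell of the tiling that defines $Y_{\tau-T}(S_i,\cdot)$. By \eqref{grid}, the shell $S_i$ separates $R_i$ from $R_{i+2}$. Between visits to these two tiles, $\gamma$ therefore has a stretch inside $S_i$ of diameter at least $2^{-k_i-J}$, which has at least $\varepsilon w(\tau)$ cells.
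\end{proof}

\section{The bottlenecks}\label{sec:bottle}

By a \emph{distance of age $\tau$} we mean $D_s$ or $\widehat D_s$ with $s\in[\tau,\tau+1]$. We want to compare two such distances $X$ and $X'$. Suppose that some pattern forces the geodesics of either distance through the same two points $p,q$. Given a threshold $m$, the ratio $X'(p,q)/X(p,q)$ is at most $m$ half of the time, or at least $m$ half of the time. In the first case $X$-geodesics have stretches that are short for $X'$. In the second case the roles are reversed. The next proposition makes this precise. The point is that an accuracy $e^{-\kappa j}$ costs only $e^{-\alpha j}$ in probability, with $\alpha$ as small as we wish. Put $\rho_0:=2de^b$.

\begin{proposition}\label{bottleneck}
For each $\alpha>0$ there exist $c_\alpha>0$ and $\tau_0$ with the following property. Let $\tau\geq\tau_0$, let $2\leq j\leq\tau/4$ be an integer, let $X,X'$ be two distances of age $\tau$ and let $m\in[1/\rho_0,\rho_0]$. Given $\cT,x,y$, call a tile \emph{useful} if it contains a stretch of $\ell$ cells of the $X$-geodesic from $x$ to $y$, with points $u$ and $v$ in its end cells, such that
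\begin{equation}\label{useful}
\ell\geq c_\alpha w(\tau)\qquad\text{and}\qquad X'(u,v)\leq m\,\ell+Ce^{-\kappa j}w(\tau).
\end{equation}
Then, after possibly replacing $(X,X',m)$ by $(X',X,1/m)$, we have
\[
E_\cT[\#\{\text{useful tiles}\}]\geq c_\alpha e^{-\alpha j}D_\cT(x,y)
\]
for all $H$, all tilings $\cT$ of depth $H$ and all $x,y$ with $D_\cT(x,y)\geq H+40$.
\end{proposition}

\begin{proof}
Take $\varepsilon,\delta$ from Proposition \ref{peierls} and write $w=w(\tau)$. We use parameters
\[
\varepsilon_1,\ k,\ l,\ T,\ \eta,\ c_1,\ A,\ M,\ c_2,\ \tau_0,
\]
chosen in this order and depending only on $d$ and $\alpha$. The first is a small multiple of $\varepsilon$. We describe a modification of the clocks in one tile $R$, which we identify with the unit cube.

\medskip\textsc{The network.} Let $\Gamma$ be the union of the main diagonals of the cubes of generation $k$ that do not meet $\partial R$. It is a connected graph whose edges join the center of such a cube to one of its corners. Let $n_0$ be the number of edges and set $\eta=\min(1,\alpha/(12n_0))$. A \emph{bead} is a cube of generation $l\geq k+5$ with a main diagonal in $\Gamma$. Along an edge the beads form a string, in which consecutive beads share exactly one point. Beads of different edges meet only if they contain a common vertex of $\Gamma$.

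On each edge choose a cube $G$ of generation $l-2$ with a main diagonal in the edge and containing neither end of it. We call $G$ a \emph{gadget}. It contains four beads. Denote the first three by $B_-,B,B_+$, and call $B$ the central bead. Note that $3B\subset G$. The points $p$ and $q$ where $B$ meets $B_-$ and $B_+$ are the \emph{pinch points}. For a pinch point $p$, let $U_i(p)$ be the union of the $2^d$ cubes of generation $l+i$ that contain $p$. Exactly two of them lie in beads, and we call these two \emph{light}.

\medskip\textsc{The modification.} We change the clocks $\omega$ of $R$ in three stages.
\begin{itemize}
\item[$\omega^0$:] In each gadget $G$, replace the clocks of $G$ and its descendants by an independent fresh sample, conditioned on an event $\mathcal G$ defined below. Add $(T-\Time(G))_+$ to the clock of $G$.
\item[$\omega^1$:] Then add $M$ to the clock of each bead.
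\item[$\omega^2$:] Then add $\eta$ to the clocks of the light cubes of $U_i(p)$, for each pinch point $p$ and $2\leq i\leq j$.
\end{itemize}
To define $\mathcal G$, start a gadget $G$ at time $T$ with i.i.d.\ clocks and apply the last two stages. Let $X_G$ and $X'_G$ be the distances from $p$ to $q$ defined like $X$ and $X'$, using only the cells inside $G$. Set $\mathcal G=\{X'_G\leq mX_G\}$. After exchanging $(X,X',m)$ with $(X',X,1/m)$ if necessary, we have $P(\mathcal G)\geq1/2$. By symmetry this probability is the same for all gadgets.

Adding $s$ to an exponential variable gives a law with density at most $e^s$ relative to the original one. So, relative to the law of $\omega$, the laws of $\omega^0,\omega^1,\omega^2$ have densities bounded by
\begin{equation}\label{density}
K_0=(2e^T)^{n_0},\qquad K_1=K_0\,e^{M2^{dl}},\qquad K_2=K_1\,e^{4n_0\eta j}\leq K_1\,e^{\alpha j/3}.
\end{equation}

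\textsc{Faulty tiles.} Put $A_i=A+\eta i/10$ and
\[
r_i=\tau-i-A_i,\qquad s_i=\tau+2-M-\eta i-i+A_i .
\]
For $i\leq j\leq\tau/4$ these are positive when $\tau_0$ is large. We declare $R$ faulty unless all of the following hold.
\begin{enumerate}[(a)]
\item For $\omega$: we have $\Delta_{\tau+1}(Q)\leq\varepsilon_1w$ for all $Q$ of generation $k$, the sum of $\Delta_{\tau+1}(G)$ over the gadgets is at most $\varepsilon_1w$, and all cubes of generation $l$ are born by time $T$.
\item For $\omega^0$: we have $I_\tau(2^{-l-2})\geq c_1w$ in $R$.
\item For $\omega^0$, each pinch point $p$ and $0\leq i\leq j$: the cubes of $U_i(p)$ are born between the times $i-A_i$ and $i+A_i$; we have $Y_{r_i}(U_i(p),2^{-l-i-2})\geq e^{-\kappa A_i}w(r_i)$; and each cube $Q$ of $U_i(p)$ satisfies $\Delta_{\Time(Q)+s_i}(Q)\leq e^{\kappa A_i}w(s_i)$.
\item For $\omega^2$: the sum of $\Delta_{\tau+1}$ over the beads is at most $e^{-\kappa M/2}w$.
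\item For $\omega^1$: we have $I_\tau(2^{-l-1})\geq c_2w$ in $R$.
\end{enumerate}
Each condition can be given probability at least $1-\delta/5$. For (a), use Lemma \ref{upper} to choose $k$, then $l$ (on which $n_0$ does not depend), and then choose $T$. For (b) and (c), the bound $K_0$ reduces the matter to i.i.d.\ clocks. Then (b) follows from Proposition \ref{lower}. The first part of (c) follows from the strong law of large numbers when $A$ is large. By \eqref{local}, Proposition \ref{lower} and Markov's inequality, the other two parts fail with probability at most $Cn_0\sum_i(A_i^{-2}+e^{-\kappa A_i})$. This tends to $0$ as $A\to\infty$, uniformly in $M$ and $j$. In (d), each term is at most $1$ plus the value of $\Delta_{\tau+1-M}$ on that bead for $\omega^0$, so its mean is at most $1+CK_0e^{-\kappa M}w$. It suffices to take $M$ and $\tau_0$ large. Finally (e) follows from Proposition \ref{lower} and the bound $K_1$.

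Suppose that (c) holds. From $\omega^0$ to $\omega^2$, the splittings of a light cube of $U_i(p)$ and of its descendants are delayed by at least $M-1+\eta i$. So for $\omega^2$, up to time $\tau+1$, any two points of this cube are joined by a chain of at most $e^{\kappa A_i}w(s_i)$ cells. By \eqref{growth}, for $M$ large,
\begin{equation}\label{light}
e^{\kappa A_i}w(s_i)\leq e^{-\kappa M/2}\cdot e^{-\kappa A_i}w(r_i)
\qquad\text{and}\qquad
e^{\kappa A_j}w(s_j)\leq e^{-\kappa j}w .
\end{equation}

Now take a triple that is costly for the $X$-geodesic from $x$ to $y$ and has no faulty tile. Replace $\omega$ by $\omega^2$ in its three tiles, and let $\gamma$ be the new $X$-geodesic. \emph{We claim that one of the three tiles is useful for the new clocks.}

\medskip\textsc{The geodesic uses a network.} A point of $\partial R$ lies in an unmodified cube of generation $k$, which touches a bead. By (a) and (d), any two boundary points of one of the three tiles are now joined by a chain of at most $3\varepsilon_1w$ cells. Redraw the old geodesic between its first and last visits to the triple. This shows that $X(x,y)$ has decreased by at least $(\varepsilon-C\varepsilon_1)w$.

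Suppose that in each of the three tiles, the beads visited by $\gamma$ are within $2^{-k}$ of each other, in the scale of that tile. Then the modified cells of $\gamma$ lie in the gadgets and in at most $3\cdot5^d$ cubes of generation $k$. Redraw $\gamma$ with the old cells between its first and last visits to each of these cubes. By (a), the old distance exceeds the new one by at most $C\varepsilon_1w$. This is a contradiction when $\varepsilon_1$ is small. So in one of the tiles, say $R$, the geodesic $\gamma$ visits two beads at distance more than $2^{-k}$.

\medskip\textsc{The geodesic crosses a gadget.} By (d) and \eqref{reroute}, the stretch of $\gamma$ between its first and last visits to the beads of $R$ has fewer than $c_1w$ cells, if $M$ is large. Call \emph{excursion} a maximal run of cells of this stretch that lie outside these beads. The cells of $R$ outside the beads are the same for $\omega^0$ and $\omega^2$, and the beads are at distance at least $2^{-k}$ from $\partial R$. By (b), every excursion therefore has diameter less than $2^{-l-2}$. By \eqref{grid}, two beads visited in succession intersect.

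Removing the central beads cuts the union of the beads into components, each contained in the ball of radius $2^{-k-1}$ around a vertex of $\Gamma$. The adjacent central beads lie in that ball too. So $\gamma$ visits two components. Hence in some gadget $G$ it visits $B_-$, $B$ and $B_+$ in succession, in this order or the reverse, with no other bead in between. The two orders are treated in the same way, and we take the first.

\medskip\textsc{The geodesic is pinched.} Consider this passage from $B_-$ to $B$. We show that the first cell in $B$ contains a point $u\in U_j(p)$. If there is no excursion in between, that cell contains $p$. Otherwise let $\mathcal E$ be the excursion. It meets the preceding cell at a point $u'\in B_-$ and the following cell at a point $u\in B$. These points lie in opposite orthants at $p$, so $|u'-p|\leq|u'-u|\leq\diam\mathcal E$. Thus $\mathcal E$ lies within $2\diam\mathcal E$ of $p$. Let $i\geq0$ be the largest integer with $\mathcal E\subset U_i(p)$. Then $\diam\mathcal E\geq2^{-l-i-2}$.

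If $i\leq j$, then $\mathcal E$ has at least $e^{-\kappa A_i}w(r_i)$ cells by (c). But $u'$ and $u$ are joined through $p$, in the two light cubes of $U_i(p)$, by at most $2e^{\kappa A_i}w(s_i)$ cells. For $M$ large, \eqref{light} then contradicts \eqref{reroute}. So $i>j$ and $u\in U_j(p)$.

Likewise, the last cell in $B$ before the passage to $B_+$ contains a point $v\in U_j(q)$. Consider the stretch of $\gamma$ from the cell of $u$ to the cell of $v$, and let $\ell$ be its number of cells. It lies in $3B\subset G$. The points $u,v$ lie in light cubes of $U_j(p)$ and $U_j(q)$, so \eqref{light} gives
\[
X_G\leq\ell+Ce^{-\kappa j}w\qquad\text{and}\qquad X'(u,v)\leq X'_G+Ce^{-\kappa j}w .
\]
Since $\Time(G)\leq T$, the gadget evolves as in the definition of $\mathcal G$, and $X'_G\leq mX_G$. This gives the second inequality in \eqref{useful}. The stretch also contains a run of diameter at least $2^{-l-1}$ made of cells contained in neither $U_2(p)$ nor $U_2(q)$. These are cells for $\omega^1$ as well, so $\ell\geq c_2w$ by (e). The claim is proved.

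\medskip\textsc{Counting.} By the claim and \eqref{density}, each fixed triple satisfies
\[
P_\cT(\text{it is costly and has no faulty tile})\leq K_1^3e^{\alpha j}\,P_\cT(\text{one of its tiles is useful}).
\]
Sum over all triples. Tiles are faulty independently, so the left side sums to at least $cD_\cT(x,y)$ by Proposition \ref{peierls}. On the right side each tile is counted at most $C$ times.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{main}}

The main step is to show that distances at nearby times are proportional, with a summable error.

\begin{proposition}\label{ratio}
Fix $h\in[0,1]$ and let $X'_t=D_{t+h}$ or $X'_t=\widehat D_{t+h}$. There is a constant $\rho\geq1$ such that for all large $t$
\[
P\big(\|X'_t-\rho D_t\|_\infty>t^{-2}w(t)\big)\leq e^{-t}.
\]
\end{proposition}

\begin{proof}
Let $n$ be a large integer and $L=\sqrt n$. For $t\in[n,4n]$ write $X=D_t$ and $X'=X'_t$. For integers $0\leq i\leq L/2$ put
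\[
\mathsf e_i=e^{\kappa L/2}w(iL)\qquad\text{and}\qquad q_i=e^{C_2(i+1)n-n^2},
\]
where $C_2$ is a large constant. A deterministic pair $(\rho,\rho')$ is \emph{valid at step $i$} if for each $t\in[n,4n]$, with probability at least $1-q_i$,
\begin{equation}\label{valid}
X'\leq\rho X+\mathsf e_i\quad\text{and}\quad X\leq\rho'X'+\mathsf e_i\qquad\text{for all pairs of points.}
\end{equation}
We shall shrink the gap $g=\rho\rho'-1$ at each step.

\textsc{Preliminaries.} The depth of $\Quad(4n+1)$ reaches $n^2$ with probability at most $2^{dn^2}(4n+1)^{n^2}/(n^2)!\leq e^{-2n^2}$. When it does not, every point lies in exactly the same cells as some point of the grid $2^{-n^2-1}\mathbb Z^d$, and it is enough to check \eqref{valid} on this grid. Let $0\leq\tau\leq n/2$. Apply Lemma \ref{conc} to $\cT=\Quad(t-\tau)$ with $\lambda=n^3$ and $\varepsilon=n^{-10}$. Outside an event of probability $e^{-n^2}$, the depth bound holds and, for $Z\in\{X,X'\}$ and all pairs of grid points,
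\begin{equation}\label{allconc}
\big|Z-E[Z\mid\cF_{t-\tau}]\big|\leq n^{-10}E[Z\mid\cF_{t-\tau}]+n^{29}w(\tau).
\end{equation}
We have $X\leq X'$ and $E[X'\mid\cF_t]\leq de^bX$. The case $\tau=0$ thus shows that $(\rho_0,1)$ is valid at step $0$.

\textsc{Contraction.} Suppose that $(\rho,\rho')$ is valid at step $i\leq L/2-1$, with $\rho\leq\rho_0$, $\rho'\leq1$ and $g>n^{-7}$. We claim that by lowering one of the two numbers we get a pair with gap $(1-n^{-1/4})g$ that is valid at step $i+1$.

Set $m=\sqrt{\rho/\rho'}$, so that $\rho-m\geq cg$ and $\rho'-1/m\geq cg$. Apply Proposition \ref{bottleneck} with
\[
\tau=(i+1)L,\qquad j=\lceil8\kappa^{-1}\log n\rceil,\qquad\alpha=\kappa/40,
\]
to the process started from $\cT=\Quad(t-\tau)$. Seen from time $t-\tau$, the distances $X$ and $X'$ are taken at times $\tau$ and $\tau+h$. So whether they have to be exchanged does not depend on $t$. The two cases are symmetric, and we treat the one without exchange, in which $\rho$ is lowered.

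Fix $x,y$ and let $\Lambda$ be the number of useful tiles. Cut the $X$-geodesic at the ends of the $\Lambda$ corresponding stretches, which are disjoint. Use \eqref{useful} on these stretches and \eqref{valid} on the $\Lambda+1$ remaining pieces. On the event \eqref{valid} we get
\begin{align*}
X'(x,y)&\leq\rho X(x,y)-(\rho-m)c_\alpha w(\tau)\Lambda+C(\Lambda+1)\big(\mathsf e_i+e^{-\kappa j}w(\tau)\big)\\
&\leq\rho X(x,y)-cg\,w(\tau)\Lambda+w(\tau),
\end{align*}
because $\mathsf e_i\leq e^{-\kappa L/2}w(\tau)$ and $e^{-\kappa j}\leq n^{-8}\leq g/n$.

Let $F$ be the event that \eqref{valid} fails. On $F$ the last bound holds up to an error $C\Delta_{t+1}$, since $c_\alpha w(\tau)\Lambda\leq X(x,y)$. The exponential tail of $\Delta_{t+1}/w(t+1)$ and \eqref{growth} give $E[C\Delta_{t+1}\mathbf 1_F]\leq e^{Cn}q_i$. So $E[C\Delta_{t+1}\mathbf 1_F\mid\cF_{t-\tau}]\leq1$ outside an event of probability $e^{Cn}q_i$. We discard this event, and the exceptional event of \eqref{allconc}.

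Let $N=D_\cT(x,y)$. Following a shortest chain of tiles shows that the conditional means of $X(x,y)$ and $X'(x,y)$ given $\cF_{t-\tau}$ are at most $CNw(\tau)$. If $N\geq n^2+40$, the conditional mean of $\Lambda$ is at least $cn^{-1/5}N$ by Proposition \ref{bottleneck}. Whatever the value of $N$, we obtain
\[
E[X'\mid\cF_{t-\tau}]\leq(\rho-cn^{-1/5}g)\,E[X\mid\cF_{t-\tau}]+Cn^2w(\tau).
\]
By \eqref{allconc}, it follows that $X'\leq(\rho-cn^{-1/5}g+Cn^{-10})X+Cn^{29}w(\tau)$ on the grid, hence everywhere. The last term is less than $\mathsf e_{i+1}$, and $n^{-10}$ is negligible compared with $n^{-1/5}g$. The other inequality in \eqref{valid} persists because $\mathsf e_i\leq\mathsf e_{i+1}$. The total failure probability is at most $q_{i+1}$ if $C_2$ is large. This proves the claim.

\textsc{Conclusion.} Since $\rho_0(1-n^{-1/4})^{L/2-1}\leq n^{-7}$, we reach a pair $(\rho_n,\rho'_n)$ with gap in $[0,n^{-7}]$ that is valid at some step $i\leq L/2$. For $t\in[n,4n]$ we have $\mathsf e_i\leq e^{-\kappa n/4}w(t)$, and $\Delta_t\leq n^2w(t)$ except with probability $e^{-cn^2}$. Hence with probability at least $1-e^{-cn^2}$,
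\[
\|X'_t-\rho_nD_t\|_\infty\leq Cn^{-5}w(t)\qquad\text{and}\qquad\Delta_t\leq n^2w(t).
\]
By Proposition \ref{lower}, $\Delta_t\geq cw(t)$ with probability at least $1/2$. Taking $t=2n$, we deduce that $|\rho_n-\rho_{2n}|\leq Cn^{-5}$. Along the powers of two, $\rho_n$ thus has a limit $\rho$, and $|\rho_n-\rho|\leq Cn^{-5}$. Replacing $\rho_n$ by $\rho$ adds an error of at most $Cn^{-3}w(t)$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $e^\theta$ be the constant of Proposition \ref{ratio} for $X'_t=D_{t+1}$. Since $cw(t)\leq E\Delta_t\leq w(t)$, that proposition and Lemma \ref{upper} give $E\Delta_{n+1}=(e^\theta+O(n^{-2}))E\Delta_n$. Hence $ce^{\theta t}\leq w(t)\leq Ce^{\theta t}$, and $\theta\geq\kappa>0$. By the Borel--Cantelli lemma, the increments of $e^{-\theta n}D_n$ are almost surely summable for the uniform norm. Let $D_\infty$ be the limit.

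The function $D_\infty$ is symmetric and satisfies the triangle inequality. By \eqref{equi} and Fatou's lemma, it vanishes on the diagonal and is continuous. By Proposition \ref{lower} it is positive off the diagonal. It is therefore a metric, and by compactness it induces the usual topology. Any limit point of the middle cells of the geodesics from $x$ to $y$ is a midpoint of $x$ and $y$ for $D_\infty$, so $D_\infty$ is geodesic.

Next apply Proposition \ref{ratio} to $D_{t+1/k}$ and $t\in k^{-1}\mathbb N$. The $k$-th power of its constant must be $e^\theta$. So $e^{-\theta t}D_t\to D_\infty$ almost surely along $k^{-1}\mathbb N$. The case $X'_t=\widehat D_t$ gives a constant $\widehat c$ such that $e^{-\theta t}\widehat D_t\to\widehat cD_\infty$ along the same sets. Both distances are monotone in $t$, so letting $k\to\infty$ gives the convergence over real times.

It remains to see that $\theta<1$. Let $F(t)$ be the least number of steps needed to go from $0$ to $(1,0,\dots,0)$, when each step runs along a whole edge of a cell of $\Quad(t)$. The $D_t$-distance between these two corners is at most $F(t)$. Refining each step inside its own cell gives $EF(s+t)\leq EF(s)\,EF(t)$. Fatou's lemma then yields $e^\theta\leq EF(1)$. The number of steps on the straight route is a Yule process, with mean $e$ at time $1$. With positive probability, at time $1$ all cubes of generation two are born, and only $[\frac14,\frac12]\times[0,\frac14]^{d-1}$ has been split, so finely that the straight route has more than $8$ steps. Going around the rectangle $[0,1]\times[0,\frac12]\times\{0\}^{d-2}$ then takes $8$ steps. Hence $EF(1)<e$.
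\end{proof}

\subsection{Proof of Corollary \ref{discrete}}

\begin{proof}
We have $1+bn=\#\Quad(\sigma_n)\sim We^{b\sigma_n}$, so the convergence follows from Theorem \ref{main}. Let $Q_1$ and $Q_2$ be the children of the unit cube containing the opposite corners $x$ and $y$, and let $Q_3$ be a third child. Measure time from the first splitting. Let $\delta_1,\delta_2$ be the limits of the rescaled internal diameters of $Q_1,Q_2$, and let $W_3$ be the analogue of $W$ in $Q_3$. The first clock cancels out in $W^{-\theta/b}D_\infty$, and we find
\[
0<W^{-\theta/b}D_\infty(x,y)\leq W_3^{-\theta/b}(\delta_1+\delta_2).
\]
The variables $\delta_1,\delta_2,W_3$ are independent, and $\delta_i$ is the product of $e^{-\theta\omega_{Q_i}}$ and an independent finite variable. The right side thus takes arbitrarily small values with positive probability, so the middle term is not constant.
\end{proof}

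\subsection{Proof of Corollary \ref{geodesics}}

\begin{proof}
Fix a dyadic cube $Q$ and let $U=3Q\cap[0,1]^d$. Let $\omega^h$ be obtained from $\omega$ by adding $h$ to the clocks of the cubes of generation $\Gen(Q)$ in $U$. Take $h<h'$ such that $\omega^h$ and $\omega^{h'}$ have positive entries and satisfy the conclusions of Theorem \ref{main}, with limits $D^h\geq D^{h'}$. For large $t$, the tiling for $\omega^{h'}$ at time $t$ agrees with the tiling for $\omega^h$ at time $t$ outside $U$, and at time $t-(h'-h)$ inside $U$. By uniform convergence, discrete geodesics between close points eventually stay close to these points. So $D^{h'}=D^h$ locally outside $U$, and $D^{h'}=e^{-\theta(h'-h)}D^h$ locally in the interior of $U$ relative to $[0,1]^d$.

If a $D^h$-geodesic from $x$ to $y$ meets this interior, then $D^{h'}(x,y)<D^h(x,y)$. If a $D^{h'}$-geodesic avoids $U$, then $D^{h'}(x,y)=D^h(x,y)$. So geodesics of both kinds coexist for at most one such value of $h$. By Fubini's theorem, they almost surely do not coexist for $\omega$. Two distinct geodesics from $x$ to $y$ have distinct ranges, so they would be of these two kinds for some $Q$. This proves uniqueness.

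A Hausdorff limit point of discrete geodesics is a connected compact set containing $x$ and $y$. By Theorem \ref{main}, its points $z$ satisfy $D_\infty(x,z)+D_\infty(z,y)=D_\infty(x,y)$. It is thus contained in the unique geodesic. That geodesic is an arc from $x$ to $y$, so the two sets are equal.
\end{proof}

\section{Other quadtrees}\label{sec:comments}

We end with informal comments on the model of \cite{FB,Cur}, in which a rectangle splits at a rate equal to its area and at a uniform point.

\paragraph{What is common.} In both models the cells form a fragmentation process, and each cell carries an independent, time-changed copy of the whole. The children of a cell also share a point. The upper bounds of Lemma \ref{upper} use little more than this.

\paragraph{What is different.} The rest of the proof uses two features of the dyadic quadtree. Its cells are aligned, which gives \eqref{grid} and Lemma \ref{geometry}. And a cell can be made cheaper by a fixed factor, at a bounded cost in probability, without moving any boundary. In the Finkel--Bentley quadtree the cost of a cell is set by its area, so changing that cost changes the way the cell is glued to its neighbors.

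\medskip
\noindent\textbf{Open Question.} Does the analogue of Theorem \ref{main}, with a power of $t$ in place of $e^{\theta t}$, hold for the Finkel--Bentley quadtree? In the dyadic case, what is the value of $\theta$?

\end{document}
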